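\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ep}{\epsilon}
\newcommand{\til}{\widetilde}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Veering sections and the asymptotic dimension of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mapping class group of a surface of genus $g$ with $n$
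punctures has asymptotic dimension at most $6g-6+2n$. Its asymptotic
dimension therefore grows linearly with the complexity of the surface,
where the previous upper bound was quadratic. We deduce that the asymptotic
dimension of Teichm\"uller space is exactly $6g-6+2n$. The main tool is a
section of a veering triangulation, which takes the place of a hierarchy of
curve graphs.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $S=S_{g,n}$ be an orientable surface of genus $g$ with $n$ punctures and
negative Euler characteristic, and set $\xi(S)=3g-3+n$. The mapping class
group $\Mod(S)$ acts properly on the Teichm\"uller space $\Teich(S)$, a cell
of dimension $2\xi(S)$. This paper concerns the \emph{asymptotic dimension}
of these two spaces, Gromov's large-scale version of covering dimension.

Bestvina--Bromberg--Fujiwara \cite{BBF} proved that both are finite, and
Behrstock--Hagen--Sisto \cite{BHS} bounded them by a quadratic function of
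$\xi(S)$. The known lower bounds are linear. In particular
$\asdim\Mod(S)$ is at least the virtual cohomological dimension \cite{Dra},
which for $g\ge2$ is $4g-5$ if $n=0$ and $4g-4+n$ otherwise \cite{Har}. This
left open whether the true rate of growth is linear, and to our knowledge the
quadratic bound has not been improved. We show that it is linear:

\begin{theorem}[Linear bound]\label{th:mod}
For every $S=S_{g,n}$ of negative Euler characteristic,
\[
\asdim\Mod(S)\le 6g-6+2n .
\]
If $g\ge2$ and $n\ge1$, then in fact $\asdim\Mod(S)\le 6g-5+n$.
\end{theorem}

For a closed surface this places $\asdim\Mod(S)$ between $4g-5$ and $6g-6$.
We do not decide whether it equals the virtual cohomological dimension. For
Teichm\"uller space, on the other hand, we obtain the exact value:

\begin{theorem}[Teichm\"uller space]\label{th:teich}
With the Teichm\"uller metric,
\[
\asdim\Teich(S_{g,n})=6g-6+2n .
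\]
\end{theorem}

\subsection*{Labels from the veering triangulation}
The quadratic bound comes from passing through the curve graphs of subsurfaces
one level of complexity at a time, at a linear cost for each level. Minsky and
Taylor \cite{MT} showed that subsurfaces of all complexities can instead be
seen simultaneously, as subcomplexes of the \emph{sections} of a veering
triangulation. Their estimates are uniform because sections are built from
singularity-free rectangles, which depend only on a pair of foliations, and
because a section has only linearly many edges. We use the same two features.

Suppose $S$ is closed. We fix a measured lamination $\nu$ and a hyperbolic
metric $X_0$, as in Section~\ref{horocyclic}, and write $\ell_x$ for length in
the metric $x\cdot X_0$, where $x\in\Mod(S)$. Each $x$ determines a quadratic
differential with vertical foliation $\nu$. We cut its veering triangulation
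at a very small width to obtain a section, and extract \emph{labels} from the
subgraphs of short edges of this section. Most labels survive a bounded change
in $x$. Averaging them gives the following, in which two mapping classes are
called \emph{adjacent} if they are at distance one in a fixed word metric.

\begin{theorem}[Stable labels]\label{th:labels}
Let $S$ be closed of genus $g\ge2$. Given $H\ge1$ and $\ep>0$ there is a
constant $C$ with the following property. For any $a>0$ let
\[
\cS=\{x\in\Mod(S): a/H\le \ell_x(\nu)\le a\}.
\]
There is a set $V$ containing the simple closed curves of $S$, and a map
$\Phi$ from $\cS$ to the probability measures on $V$, such that:
\begin{enumerate}
\item If $x,x'\in\cS$ are adjacent then $\|\Phi(x)-\Phi(x')\|_\infty\le\ep$.
\item The support of $\Phi(x)$ has at most $6g-6$ elements.
\item The curves in $\supp\Phi(x)$ have $\ell_x\le C$, and they form a union
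of two multicurves.
\item If $v\in V$ is not a curve, then $\{x:v\in\supp\Phi(x)\}$ is a union of
at most $C$ sets of diameter at most $C$.
\end{enumerate}
\end{theorem}

The point is that $\Phi$ uses many curves only on subsets lying near
correspondingly small subgroups. The dimension spent on the labels is then
recovered in the fibers, and an induction on genus closes with no loss.

\subsection*{Related and motivating work}
Theorem~\ref{th:mod} is the analogue of the bound for an arithmetic lattice by
the dimension of its symmetric space \cite{Ji}. Bell--Fujiwara \cite{BF}
proved that curve graphs have finite asymptotic dimension, and computed
$\asdim\Mod(S)$ in genus at most two.

The closest earlier work in method is that of Bestvina--Bromberg \cite{BB},
who obtained a linear bound for the curve graph using covers built from train
track splitting sequences. Bartels--Bestvina \cite{BaBe}, in their proof of
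the Farrell--Jones conjecture for $\Mod(S)$, also construct covers by
combining flow toward a lamination with a separate treatment of subsurfaces.
Organizing a degenerating flat surface by its complexes of short saddle
connections goes back to Masur--Smillie \cite{MS}.

The veering triangulation is due to Agol \cite{Ago}, and its description by
rectangles to Gu\'eritaud \cite{Gue}. The section we use is dual to a train
track in Agol's maximal splitting sequence, and Lemma~\ref{hull} is a version
of the rectangle hull of \cite[Section 4]{MT}. For other applications of the
methods of \cite{MT} see \cite{MT2,Str,MSTY}. Finally, Lemma~\ref{weighted} is
a coarse analogue of the classical refinements of the Hurewicz formula for
maps whose fibers vary in dimension. Its proof uses the two-parameter chains
of Brodskiy--Dydak--Levin--Mitra \cite{BDLM}.

\subsection*{Summary of the paper}
Section~\ref{background} collects what we need about asymptotic dimension,
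veering triangulations and horocyclic foliations.

In Section~\ref{sections} we construct the section of a given width. We show
that it is determined by finitely many orbits of segments in the tree dual to
$\nu$, which we call \emph{whiskers}, and that its edge heights split into at
most $6g-6$ scales.

In Section~\ref{clusters} we group the zeros into \emph{clusters} using the
short edges. An infinite cluster produces a curve. When the clusters are
finite the whiskers are stable up to a bounded ambiguity, and they either
detect a flat cylinder or nearly determine $x$. This proves
Theorem~\ref{th:labels}.

In Section~\ref{dimension} we convert labels into covers and prove
Theorems~\ref{th:mod} and~\ref{th:teich}.

\section{Background}\label{background}

\subsection{Asymptotic dimension}\label{asdim}
An \emph{$s$-chain} in a metric space $Z$ is a finite sequence whose
consecutive terms are at distance at most $s$. The \emph{$s$-components} of
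$A\subset Z$ are the classes of points joined by $s$-chains in $A$. We have
$\asdim Z\le m$ if there is a \emph{control function} $f$ such that, for each
$s$, the space $Z$ is a union of $m+1$ subsets whose $s$-components have
diameter at most $f(s)$. A family of spaces satisfies this bound
\emph{uniformly} if one control function works for all of them.

The following facts can be found in \cite{BD,BDLM}.
\begin{enumerate}
\item[(D1)] Asymptotic dimension is a coarse invariant. It is monotone under
inclusion, and subadditive for products and for extensions of finitely
generated groups. It equals $k$ for $\Z^k$, $1$ for nontrivial free groups,
and $2$ for $\HH^2$ and closed hyperbolic surface groups.
\item[(D2)] Suppose $\asdim Z_i\le m$ uniformly. Then unions of boundedly many
$Z_i$ have $\asdim\le m$ uniformly. Moreover $\asdim\bigcup Z_i\le m$,
provided that for each $r$ there is a subset $Y_r$ with $\asdim Y_r\le m$ such
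that the sets $Z_i\ssm Y_r$ are pairwise at distance at least $r$.
\item[(D3)] If $\varphi\colon Z\to\R$ is Lipschitz, and for each $R$ the sets
$\varphi^{-1}[b,b+R]$ have $\asdim\le m$ uniformly in $b$, then
$\asdim Z\le m+1$.
\item[(D4)] If $\asdim Z\le k\le m$, then for each $s$ there are $m+1$ subsets
of $Z$ with bounded $s$-components such that each point lies in at least
$m+1-k$ of them. The bound depends only on $s$, $m$ and the control function.
\end{enumerate}

\subsection{Veering triangulations}\label{veering}
From here through Section~\ref{clusters}, $S$ is closed of genus $g\ge2$, and
we write $G=\Mod(S)$ and $\Gamma=\pi_1(S)$.

Let $q$ be a holomorphic quadratic differential on $S$ with no horizontal or
vertical saddle connections. Its flat metric is CAT(0) on the universal cover
$\til S$. The \emph{width} and \emph{height} of a path are its total
horizontal and vertical variations. A flat geodesic minimizes both among paths
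with the same endpoints in $\til S$.

A \emph{singularity-free rectangle} in $\til S$ has horizontal and vertical
sides and no zero in its interior. A saddle connection which is a diagonal of
such a rectangle is a \emph{$\tau$-edge}. A maximal singularity-free rectangle
has one zero on each side. These four zeros span a tetrahedron, whose top edge
joins the horizontal sides and whose bottom edge joins the vertical sides. The
width and height of the tetrahedron are those of its rectangle.

\begin{theorem}[\cite{Gue}; see {\cite[Section 2.1]{MT}}]
Let $S^\circ$ be $S$ with the zeros of $q$ removed. The tetrahedra of the
maximal rectangles form an ideal triangulation $\tau$ of $S^\circ\times\R$,
and their maps to their rectangles assemble into a fibration
$S^\circ\times\R\to S^\circ$.
\end{theorem}

A \emph{section} is a subcomplex of $\tau$ meeting each fiber exactly once. It
projects to a triangulation of $S$ by $\tau$-edges, whose vertices are the
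zeros. We use the same name for this triangulation and for its lift to
$\til S$.

The tetrahedra just below and just above an edge or face are obtained by
extending its rectangle horizontally and vertically, respectively. Thus, as we
move up through $\tau$, widths of tetrahedra strictly decrease and heights
strictly increase. We write $Q(e)$ for the tetrahedron with top edge $e$. It
has the same height as $e$. If $e$ crosses a wider $\tau$-edge $e'$, then the
rectangle of $e'$ crosses that of $e$ from left to right. Since the endpoints
of $e'$ obstruct the horizontal extension, $e'$ is at least as wide as $Q(e)$.

\subsection{Horocyclic foliations}\label{horocyclic}
Fix a minimal measured lamination $\nu$ on $S$ whose complement consists of
\[
N=4g-4
\]
ideal triangles. Let $\cT$ be the dual $\R$-tree. The group $\Gamma$ acts
freely on $\cT$, with translation lengths $\|\gamma\|=i(\gamma,\nu)$. The set
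$P$ of branch points of $\cT$ is identified with the set of complementary
triangles in $\til S$. Each $p\in P$ has three directions, cyclically ordered
by the orientation of $S$. None of this depends on a hyperbolic metric.

Given a hyperbolic metric $X$, each triangle has a central region bounded by
three mutually tangent horocyclic arcs of length $1$. The points of tangency
are within distance $1$ of the center. The three remaining spikes are foliated
by horocyclic arcs, of length $e^{-s}$ at depth $s$. These arcs extend across
$\nu$ to the \emph{horocyclic foliation} $F_\nu(X)$, whose transverse measure
is length along $\nu$ and whose leaves meet $\nu$ in sets of length zero. We
need two facts about it \cite{Thu,Mir,CF}.
\begin{enumerate}
\item[(H1)] The map $X\mapsto F_\nu(X)$ is a homeomorphism from $\Teich(S)$
onto an open set of measured foliations.
\item[(H2)] Collapsing each central region, and each horocyclic arc in a spike,
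to a point maps $X$ onto a flat surface with vertical foliation $\nu$,
horizontal foliation $F_\nu(X)$ and area $\ell_X(\nu)$. Each triangle gives one
simple zero. The map is isometric along leaves of $\nu$, and it takes a path of
length $L$ to one of height at most $L$.
\end{enumerate}

Foliations corresponding to minimal maximal laminations form a residual set.
By (H1), applied to the countably many laminations $x^{-1}\nu$, we can
therefore fix $X_0$ so that $F_\nu(x\cdot X_0)$ is of this kind for every
$x\in G$. Let $X_x=x\cdot X_0$, and let $q_x$ be the flat surface given by
(H2). It has no horizontal or vertical saddle connections.

We identify the zeros of $q_x$ in $\til S$ with $P$, and the space of vertical
leaves with $\cT$. Flat geodesics project to geodesics in $\cT$, and horizontal
segments project isometrically. For $p,p'\in P$, let $d_x(p,p')$ be the
distance between the centers of the two triangles in $\til X_x$. If $l$ is a
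side of a triangle, $d_x(p,l)$ is the distance from the center of $p$ to $l$.

\begin{lemma}\label{hyperbolic}
There are constants $D\ge1$ and $\kappa\ge2$, depending only on $X_0$ and the
word metric, such that:
\begin{enumerate}
\item Each segment of length $1$ in a horocyclic leaf of $\til X_x$ meets some
triangle at a point within $D$ of its center.
\item A point within $L$ of all three sides of an ideal triangle is within
$L+2$ of its center.
\item If $x,x'$ are adjacent, then $\ell_{x'}(\nu)\le\kappa\,\ell_x(\nu)$ and
$d_{x'}(p,u)\le\kappa\,d_x(p,u)+\kappa$ for every $p\in P$ and every triangle
or side $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an integer $k\ge0$, the parts of spikes between depths $k$ and $k+1$ form
$3N$ orbits of sets of diameter at most $2$. Hence at most $c=c(X_0)$ of them
meet our segment. A leaf crosses each triangle at most once, so these parts
contribute at most $ce^{-k}$ to its length. The total length is $1$, so some
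spike is met at bounded depth. This proves (1).

For (2), let $o$ be the center and $y$ the given point. As seen from $o$, one
of the sides lies entirely at angle at least $\pi/3$ from $y$. The law of
cosines shows that this side is at distance at least $d(o,y)-2\log2$ from $y$.

For (3), the marked surfaces $X_x$ and $X_{x'}$ differ by a uniformly
bilipschitz map. Its lift takes each geodesic, and hence the center of each
ideal triangle, a bounded distance from the corresponding one.
\end{proof}

\section{Sections and whiskers}\label{sections}

Throughout this section fix $\theta>0$ which is not the distance between two
points of $P$ in $\cT$. An edge or tetrahedron is \emph{narrow} if its width is
less than $\theta$, and \emph{wide} otherwise.

\begin{lemma}\label{section}
The frontier between the wide and narrow tetrahedra of $q_x$ is a section
$T_x$. For a narrow $\tau$-edge $e$, the following are equivalent: $e$ belongs
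to $T_x$; $Q(e)$ is wide; $e$ crosses no wider narrow $\tau$-edge. All edges of
$T_x$ are narrow.
\end{lemma}

\begin{proof}
The fiber over a point $z$ runs through a bi-infinite sequence of tetrahedra
whose rectangles contain $z$. Only finitely many such rectangles have bounded
width and height. So the widths tend to infinity going down, and the heights
tend to infinity going up. The widths tend to zero going up, since the vertical
separatrices are dense. By monotonicity, the fiber passes from wide to narrow
tetrahedra exactly once. Hence the frontier is a section.

Among the tetrahedra containing an edge $e$, the widest is $Q(e)$ and the
narrowest has the width of $e$. So $e$ is in $T_x$ exactly when $e$ is narrow
and $Q(e)$ is wide. Finally, the bottom edge of $Q(e)$ crosses $e$ and has the
width of $Q(e)$, while every wider $\tau$-edge crossing $e$ is at least this
wide.
\end{proof}

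\subsection*{Recovering the section from the tree}
Each direction at $p\in P$ corresponds to a sector between two vertical
separatrices, and this sector contains one horizontal separatrix of $q_x$. The
image in $\cT$ of its initial segment of length $\theta$ is the \emph{whisker}
of $x$ in that direction. There are $3N$ orbits of whiskers.

\begin{lemma}\label{parallel}
Two horizontal segments without interior zeros which project onto the same
segment of $\cT$ either coincide or are the horizontal sides of a
singularity-free rectangle.
\end{lemma}

\begin{proof}
Join the segments along a nonsingular vertical leaf, and slide this connecting
arc in both directions. Suppose it met a zero before reaching their ends. Then
the two horizontal segments would continue into different sectors at that
zero, and their images in $\cT$ would diverge.
\end{proof}

\begin{proposition}[Whiskers determine the section]\label{determine}
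If $x$ and $x'$ have the same whiskers, then the edges of $T_x$ and $T_{x'}$
join the same pairs of points of $P$.
\end{proposition}

\begin{proof}
If $p$ and $p'$ are joined by a narrow $\tau$-edge, the horizontal sides of its
rectangle show that each lies on a whisker of the other. Conversely, if each
lies on a whisker of the other, we have horizontal segments from $p$ and from
$p'$ projecting onto $[p,p']$. They do not coincide, as there are no horizontal
saddle connections. By Lemma~\ref{parallel}, $p$ and $p'$ are opposite corners
of a singularity-free rectangle. So the whiskers determine the narrow
$\tau$-edges.

Let $e'$ be a $\tau$-edge with image $I\subset\cT$, and let $p\in P$ be
interior to $I$. The zero $p$ lies on one side of $e'$ or the other according
to whether the third direction at $p$ is to the left or the right of $I$. Hence
a narrower $\tau$-edge $e$ crosses $e'$ exactly when both of its endpoints are
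interior to $I$, with third directions on opposite sides. This condition does
not involve $x$. Now apply Lemma~\ref{section}.
\end{proof}

\subsection*{Short edges}
We next show that $T_x$ detects all short narrow paths between zeros.

\begin{lemma}[Rectangle hull]\label{hull}
Suppose $p,p'\in P$ are joined in $q_x$ by a path of width less than $\theta$
and height at most $L$. Then they are joined by a path of edges of $T_x$, each
of height at most $L$.
\end{lemma}

\begin{proof}
Let $w$ and $h$ be the width and height of the flat geodesic from $p$ to $p'$.
Grow a rectangle with a corner at $p$ and diagonal along this geodesic, until a
second zero $z$ appears on its boundary. Then $z$ lies on a side not containing
$p$, and $pz$ is a $\tau$-edge, of width $w_1$ and height $h_1$, say. The path
from $z$ along that side to the far corner, and then along the geodesic to
$p'$, has width $w-w_1$ and height $h-h_1$. The quantity $w+h$ has dropped by
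at least the length of the shortest saddle connection. Repeating, we join $p$
to $p'$ by narrow $\tau$-edges of height at most $L$.

If one of these edges $e$ is not in $T_x$, then $Q(e)$ is narrow. Replace $e$
by the two edges of $Q(e)$ joining its endpoints to the zero on the left side.
These are narrow and have smaller height than $e$. There are finitely many
orbits of narrow edges of height at most $L$, so this process ends.
\end{proof}

The triangulation $T_x$ of $S$ has $N$ vertices, $18g-18$ edges and $12g-12$
triangles. Call a proper subset $W$ of its edges, possibly empty,
\emph{$K$-separated} if each edge outside $W$ is more than $K$ times as tall as
each edge in $W$.

\begin{lemma}[Counting scales]\label{count}
There is $K_0=K_0(g)\ge1$ such that $T_x$ has at most $6g-6$ subsets which are
$K_0$-separated.
\end{lemma}

\begin{proof}
In each triangle the height of the tallest side is the sum of the other two.
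We claim that these $12g-12$ linear equations are independent. In a nontrivial
dependence, the coefficients of all triangles would have the same absolute
value. Orient the horizontal foliation in each triangle toward or away from
its tallest side, according to the sign of its coefficient. These orientations
would agree across every edge, which is impossible near a simple zero.

So the space $E$ of solutions has dimension $6g-6$, and the edges define linear
functionals spanning $E^*$. There are finitely many possible systems of
equations for a given $g$. Hence there is $K_0$ such that an edge lying in the
span of a set $W$ of edges is at most $K_0$ times as tall as the tallest edge
in $W$. A $K_0$-separated set therefore contains every edge in its span. These
sets are nested and proper, so their spans have distinct dimensions between $0$
and $6g-7$.
\end{proof}

\section{Clusters and stable labels}\label{clusters}

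In this section we prove Theorem~\ref{th:labels}. Rescaling $\nu$ changes
neither the horocyclic foliations nor the constants of Lemma~\ref{hyperbolic}.
So we assume that $a=1$, and that every $x$ under discussion satisfies
\[
1/H\le\operatorname{area}(q_x)=\ell_x(\nu)\le1 .
\]
A bound is called \emph{uniform} if it depends only on $g$, $X_0$, the word
metric, $H$ and $\ep$. In particular it does not depend on how $\nu$ was
scaled.

\subsection{Clusters}
Two points $p,p'\in P$ are \emph{$L$-close at $x$} if $d_{\cT}(p,p')<\theta$
and $d_x(p,p')\le L$. Let $\Pi_x(L)$ be the $\Gamma$-invariant partition of $P$
generated by this relation. Its classes are the \emph{clusters}. Let
$\Pi^\tau_x(L)$ be the partition of $P$ into components of the graph formed by
the edges of $T_x$ of height at most $L$. We write $\Pi\preceq\Pi'$ when $\Pi$
refines $\Pi'$. Set $D_1=2D+3$.

\begin{lemma}\label{compare}
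For all $L\ge 0$ we have $\Pi_x(L)\preceq\Pi^\tau_x(L)\preceq\Pi_x(L+D_1)$.
\end{lemma}

\begin{proof}
If $p,p'$ are $L$-close, the flat geodesic between them has width less than
$\theta$ and, by (H2), height at most $L$. So Lemma~\ref{hull} gives the first
relation.

Now let $pp'$ be an edge of $T_x$ of height at most $L$. The horizontal side of
its rectangle that starts at $p$ corresponds to a horocyclic segment. This runs
from a point of tangency of $p$ to a side of $p'$, and ends within $L+1$ of the
center of $p'$. Cut it into unit segments and a remainder, and let
$p_1,\dots,p_k$ be triangles given by Lemma~\ref{hyperbolic}(1) for the unit
segments. They all lie on $[p,p']\subset\cT$, and consecutive terms of
$p,p_1,\dots,p_k,p'$ are $(L+D_1)$-close.
\end{proof}

We now fix the constants. Set $D_2=3N+4$, and choose
\[
K\ge\max\{K_0,\ D_1,\ 4\kappa,\ \kappa D_2+\kappa+2,\ N+D_2+2\}.
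\]
Choose an integer $J>72g\max\{1,1/\ep\}$, and let $L_t=K^{t+1}$ for
$0\le t\le J+1$. Then take $\theta_0>0$ so small that:
\begin{enumerate}
\item[(a)] $(12g-12)\,\theta_0L_{J+1}<1/H$.
\item[(b)] If $\cF$ is a filling set of closed geodesics of length at most
$4NL_J$ in $X_0$, and $\mu$ is a measured lamination with
$\ell_{X_0}(\mu)\ge1/H$, then $i(\gamma,\mu)>4N\theta_0$ for some
$\gamma\in\cF$.
\end{enumerate}
Condition (b) can be met because there are finitely many such $\cF$ and the
space of projective measured laminations is compact. Finally, pick
$\theta\in[\theta_0/2,\theta_0]$ which is not a distance between points of $P$.

Call $t\in\{1,\dots,J\}$ \emph{regular for $x$} if no edge of $T_x$ has height
in $(L_{t-1},L_{t+1}]$. At most $36g$ values of $t$ fail to be regular. We
abbreviate $\Pi_x(L_t)$ to $\Pi_{x,t}$.

\begin{lemma}\label{regular}
\leavevmode
\begin{enumerate}
\item If $t$ is regular for $x$, then $\Pi_x(L)=\Pi_{x,t}$ for
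$2L_{t-1}\le L\le L_{t+1}$.
\item If $t$ is regular for $x$ and $x'$ is adjacent to $x$, then
$\Pi_{x',t}=\Pi_{x,t}$.
\item As $t$ ranges over the regular values for $x$, the partition $\Pi_{x,t}$
takes at most $6g-6$ values.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t$ regular and $L$ in the given range, Lemma~\ref{compare} gives
\[
\Pi^\tau_x(L_{t-1})\preceq\Pi_x(L)\preceq\Pi^\tau_x(L_{t+1})
=\Pi^\tau_x(L_{t-1}),
\]
which proves (1). By Lemma~\ref{hyperbolic}(3),
$\Pi_x(L_t/2\kappa)\preceq\Pi_{x',t}\preceq\Pi_x(2\kappa L_t)$. Since
$K\ge4\kappa$, (2) follows from (1).

The triangles of $T_x$ have width less than $\theta$ and total area at least
$1/H$. By (a), some edge is taller than $L_{J+1}$. So for regular $t$ the edges
of height at most $L_{t-1}$ form a $K_0$-separated set. This set determines
$\Pi_{x,t}$, and (3) follows from Lemma~\ref{count}.
\end{proof}

Two points of a cluster which lie in the same $\Gamma$-orbit differ by an
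element of its stabilizer. Since $\Gamma$ is torsion-free, a cluster is either
infinite with nontrivial stabilizer, or has trivial stabilizer and at most $N$
points.

\subsection{Infinite clusters}
For an invariant partition $\Pi$, let $\Pi^\perp$ be the set of essential
simple closed curves having intersection number zero with every element of
every cluster stabilizer. Let $\partial\Pi$ consist of those curves in
$\Pi^\perp$ that are disjoint from all other curves in $\Pi^\perp$.

\begin{lemma}\label{infinite}
If $\Pi=\Pi_{x,t}$ has an infinite cluster, then $\partial\Pi$ is a nonempty
multicurve of uniformly bounded length in $X_x$. If $\Pi\preceq\Pi'$, then
$\partial\Pi\cup\partial\Pi'$ is a multicurve.
\end{lemma}

\begin{proof}
Make each cluster into a graph by joining its $L_t$-close pairs. Its quotient
by its stabilizer is a finite connected graph with at most $N$ vertices. So the
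stabilizer is generated by finitely many loops of at most $2N$ edges with a
common basepoint. Let $\cF$ be the set of closed geodesics representing the
nontrivial elements among these generators and their pairwise products, for
one cluster in each orbit. Each $\gamma\in\cF$ has
\[
\ell_x(\gamma)\le4NL_J\qquad\text{and}\qquad i(\gamma,\nu)\le4N\theta .
\]

A finitely generated group acting on a tree has a fixed point once its
generators and their pairwise products do \cite[I.6.5]{Ser}. Applying this to
the tree dual to a simple closed curve, we see that $\Pi^\perp$ is the set of
simple closed curves that cross no member of $\cF$.

The set $\cF$ is nonempty, and by (b) it does not fill. So a regular
neighborhood of its union has an essential boundary component, and any such
component belongs to $\partial\Pi$. Now $\cF$ determines $\partial\Pi$, and
there are only finitely many possibilities for $x^{-1}\cF$ in $X_0$. This gives
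the length bound. The last statement holds because
$\partial\Pi'\subset(\Pi')^\perp\subset\Pi^\perp$.
\end{proof}

\subsection{Finite clusters}
In this subsection and the next, $t$ is regular for $x$ and all clusters of
$\Pi_{x,t}$ are finite.

\begin{lemma}\label{short whiskers}
The horocyclic segment in $\til X_x$ corresponding to a whisker at $p$ has
length less than $3N+3$. In particular it stays within $D_2$ of the center of
$p$.
\end{lemma}

\begin{proof}
Otherwise it contains $3N+1$ consecutive unit segments. Choose triangles
$p_1,\dots,p_{3N+1}$ for them by Lemma~\ref{hyperbolic}(1). Consecutive ones
are $D_1$-close, so all of them lie in one cluster. The leaf meets each
triangle in a single arc of length at most $1$. Hence
$p_1,p_4,\dots,p_{3N+1}$ are $N+1$ distinct points of a finite cluster, a
contradiction.
\end{proof}

Consider a whisker at $p$. The points of the cluster of $p$ that lie on it cut
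it into at most $N$ \emph{pieces}. The first piece, which starts at $p$, is the
\emph{stub} in that direction. The \emph{pattern} of $(x,t)$ consists of the
partition $\Pi_{x,t}$ together with the stubs in all directions at all points
of $P$. Whiskers can change when $x$ moves by one step, but patterns do not:

\begin{proposition}[Stability of patterns]\label{patterns}
\leavevmode
\begin{enumerate}
\item If $x'$ is adjacent to $x$ and $t$ is regular for both, then $(x,t)$ and
$(x',t)$ have the same pattern.
\item Each piece of a whisker is an initial segment of a stub. Consequently, at
most $(3N)^{3N}$ systems of whiskers give rise to any one pattern.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), the partitions agree by Lemma~\ref{regular}. Let $I$ and $I'$ be the
whiskers of $x$ and $x'$ in the same direction at $p$. If they differ, then
$I\cap I'=[p,z]$ for some $z\in P$ interior to both. The horocyclic segment for
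$I$ crosses two sides of the triangle $z$, and the one for $I'$ crosses the
third. By Lemmas~\ref{short whiskers} and~\ref{hyperbolic}(3), all three sides
are within $\kappa D_2+\kappa$ of the center of $p$ in $\til X_x$.
Lemma~\ref{hyperbolic}(2) gives
\[
d_x(p,z)\le\kappa D_2+\kappa+2\le L_t .
\]
So $z$ is in the cluster of $p$. Both stubs therefore end within $[p,z]$, and
they are equal.

For (2), let $[p',u]$ be a piece of a whisker $I$ at $p$. Then $p'$ is in the
cluster of $p$, so $d_x(p,p')\le NL_t$. Let $I'$ be the whisker at $p'$ in the
direction of $u$. If $[p',u]$ is not contained in $I'$, the two diverge at a
point $z\in P$ interior to both. As before, the horocyclic segments for $I$ and
$I'$ together cross all three sides of $z$, and so
\[
d_x(p',z)\le NL_t+D_2+2\le L_{t+1}.
\]
By Lemma~\ref{regular}(1), $z$ is in the cluster of $p$. This is impossible,
because $z$ is interior to a piece. Hence $[p',u]\subset I'$. Its interior
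contains no point of the cluster, so it is an initial segment of the stub.

Given the pattern, a whisker is thus determined by the starting point and
direction of its last piece, for which there are at most $3N$ choices. There
are $3N$ orbits of whiskers, and the count follows.
\end{proof}

\subsection{Cylinders}
A pattern need not determine $x$ up to bounded error, because it may not record
twisting in a nearly vertical cylinder. We now show that this is the only
difficulty, and that such cylinders can be read off from the pattern.

Let $\delta=\theta/N$. An element $\gamma\in\Gamma$, nontrivial and not a
proper power, is \emph{parallel} to a pattern if $\|\gamma\|\le\delta/10$ and
the axis of $\gamma$ in $\cT$ meets some stub in a segment of length at least
$\delta$. This condition involves only the pattern and the tree.

\begin{lemma}\label{cylinders}
An element parallel to the pattern of $(x,t)$ represents a simple closed curve
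of uniformly bounded length in $X_x$. For fixed $x$, the curves obtained in
this way, for all $t$, form a multicurve.
\end{lemma}

\begin{proof}
Let $\gamma$ be such an element and set $w=\|\gamma\|$. Take a horizontal
segment $I$ of length $\delta$ in $q_x$ which lies over a stub and projects
into the axis. The projections of $I$ and $\gamma I$ share a segment of length
$\delta-w$. The segments $I$ and $\gamma I$ themselves do not overlap, as there
are no closed horizontal leaves. By Lemma~\ref{parallel} they bound a
singularity-free rectangle $R$, of some height $h$, over the shared segment.

Since $\gamma$ preserves the orientations of its axis and of $\til S$, the
rectangles $R$ and $\gamma R$ lie on opposite sides of $\gamma I$. The union of
the $\gamma^kR$ therefore contains an infinite strip of horizontal width
$\delta-3w\ge\delta/2$, on which $\gamma$ translates by $(w,\pm h)$. Thus
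$\gamma$ is the core of a flat cylinder of area at least $h\delta/2$. In
particular it is simple, and $h\le2/\delta$. It is represented by a vertical
segment of length $h$ followed by part of $I$. So
$\ell_x(\gamma)\le2/\delta+D_2$ by Lemma~\ref{short whiskers}.

Let $\gamma'$ be another such curve, with width $w'$ and height $h'$, and
suppose that $h'\le h$. If $\gamma'$ crosses $\gamma$, then it crosses the
whole cylinder of $\gamma$. The parallelogram spanned by their translation
vectors then has area at least $h\delta/2$. But this area is at most
$wh'+w'h\le h\delta/5$. Hence the two curves are disjoint or equal.
\end{proof}

\begin{proposition}\label{bounded}
Suppose that no element is parallel to a given pattern. Then the set of $x$
having this pattern, for some regular $t$, is a union of uniformly boundedly
many sets of uniformly bounded diameter.
\end{proposition}

\begin{proof}
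Let $x$ have this pattern. We claim that every edge $e$ of $T_x$ has height at
most $B=30/\delta$. Suppose not, and let $R=[0,w]\times[0,h]$ be the rectangle
of $Q(e)$, so that $w\ge\theta$ and $h>B$.

The subrectangle $(0,\delta/10)\times(0,B)$ has area $3$. The orientation
double cover of $q_x$ has area at most $2$, so the subrectangle does not inject
into it. Hence some $\gamma\in\Gamma$ acts near a point of $R$ as translation
by a nonzero vector $v=(v_1,v_2)$, with $0\le v_1<\delta/10$ and $|v_2|<B$. By
continuation it acts in this way on the convex set $R\cap(R-v)$. As $\Gamma$
acts freely on $\cT$, we have $v_1>0$. It follows that the image of $R$ in
$\cT$ lies in the axis of $\gamma$, and that $\|\gamma\|=v_1$.

The horizontal separatrix from the zero on the left side of $R$ runs across
$R$. So the corresponding whisker lies in the axis of $\gamma$. One of its
pieces has length at least $\theta/N=\delta$, and by
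Proposition~\ref{patterns}(2) this piece lies in a stub. The primitive root of
$\gamma$ is then parallel to the pattern, a contradiction. This proves the
claim.

Following two sides of the rectangle of an edge $pp'$ of $T_x$, and using
Lemma~\ref{short whiskers}, we now get
\begin{equation}\label{edge bound}
d_x(p,p')\le D_2+B+1 .
\end{equation}

By Proposition~\ref{patterns}(2), it is enough to bound the distance between
two elements $x,x'$ with this pattern and the same whiskers. By
Proposition~\ref{determine}, $T_x$ and $T_{x'}$ define the same graph on $P$.
Choose a generating tuple for $\Gamma$ consisting of at most $18g$ loops in the
quotient graph, each with at most $2N$ edges and with a common basepoint. By
\eqref{edge bound}, this tuple displaces a point of $\til X_x$ by a uniformly
bounded amount, and likewise for $\til X_{x'}$.

Up to conjugacy, only finitely many tuples of this size have bounded
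displacement in $\til X_0$. The mapping class $x^{-1}x'$ takes one such
generating tuple to another. A mapping class is determined by its outer action
on $\Gamma$, so $x^{-1}x'$ lies in a fixed finite set.
\end{proof}

\subsection{The labels}
We can now assemble these cases.

\begin{proof}[Proof of Theorem~\ref{th:labels}]
Let $V$ consist of all essential simple closed curves and all patterns, and fix
an enumeration of the curves. For $t$ regular for $x$, define a label
$v(x,t)\in V$ as follows.
\begin{itemize}
\item If $\Pi_{x,t}$ has an infinite cluster, take the first curve in
$\partial\Pi_{x,t}$.
\item If all clusters are finite and some element is parallel to the pattern,
take the first curve represented by such an element.
\item Otherwise, take the pattern itself.
\end{itemize}
Let $\Phi(x)$ be the average of the point masses at $v(x,t)$ over the regular
values of $t$.

If $x$ and $x'$ are adjacent, then at least $J-72g$ values of $t$ are regular
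for both. For these values $v(x,t)=v(x',t)$, by Lemma~\ref{regular}(2) and
Proposition~\ref{patterns}(1). So $\Phi(x)$ and $\Phi(x')$ both dominate a
common measure of mass at least $1-72g/J$, which proves (1).

For fixed $x$, the label $v(x,t)$ is determined by $\Pi_{x,t}$. So (2) follows
from Lemma~\ref{regular}(3). The partitions $\Pi_{x,t}$ are nested, so the
labels of the first kind form a multicurve of bounded length by
Lemma~\ref{infinite}. Those of the second kind do so by Lemma~\ref{cylinders}.
This is (3), and (4) is Proposition~\ref{bounded}.
\end{proof}

\section{From labels to dimension}\label{dimension}

\subsection{A weighted fibering lemma}
The next lemma lets us trade the dimension of a simplex against the dimension
of the set lying over it.

\begin{lemma}\label{weighted}
For each $m\ge1$ there is $\ep_m>0$ with the following property. Let $r>0$, and
let $\Phi$ map a metric space $Z$ to the probability measures on a set $V$
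whose supports have at most $m+1$ elements. Suppose that:
\begin{enumerate}
\item $\|\Phi(z)-\Phi(z')\|_\infty\le\ep_m$ whenever $d(z,z')\le r$.
\item For each $\sigma\subset V$ with $1\le|\sigma|\le m+1$, the set
$Z_\sigma=\{z:\sigma\subset\supp\Phi(z)\}$ has
$\asdim Z_\sigma\le m+1-|\sigma|$, with a control function $f$ independent of
$\sigma$.
\end{enumerate}
Then $Z$ is a union of $m+1$ sets whose $r$-components have diameter bounded in
terms of $m$, $r$ and $f$.
\end{lemma}

\begin{proof}
Set $\eta_k=(4(m+1)^2)^{-k-1}$ and $\ep_m=\eta_{m+1}$. An
\emph{$(s,\eta)$-chain} is an $s$-chain along which $\Phi$ changes by at most
$\eta$ at each step.

For $z\in Z$, list the coordinates of $\Phi(z)$ as
$\phi_1\ge\phi_2\ge\cdots$. Let $k(z)\le m+1$ be the least $k\ge1$ with
$\phi_{k+1}\le\eta_k$. If $k(z)=k$ then $\phi_k>\eta_{k-1}$. So the set
$\sigma(z)$ of coordinates exceeding $\eta_k$ has exactly $k$ elements. Since
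$\eta_{k-1}>2\eta_k$, this set is constant along any $(s,\eta_k)$-chain in
$Z^k=\{z:k(z)=k\}$.

\smallskip
\emph{Step 1.} We claim that for any $s$, the set $Z^k$ is a union of sets
$B_k^0,\dots,B_k^m$ in which $(s,\eta_k)$-chains have diameter bounded in terms
of $m,s,f$, and have $\Phi$-images of diameter at most $(m+1)^2\eta_k$.

For each $\sigma$ of size $k$, use (D4) to choose
$U^0_\sigma,\dots,U^m_\sigma\subset Z_\sigma$ with bounded $s$-components, so
that each point of $Z_\sigma$ is in at least $k$ of them. Also choose $k-1$ of
the elements of $\sigma$. Put $z\in Z^k$ in $B_k^j$ if $z\in U^j_{\sigma(z)}$
and none of the $k-1$ chosen coordinates of $\Phi(z)$ lies in
\[
\eta_k\cdot\bigl([j,j+1)+(m+1)\Z\bigr).
\]
Each chosen coordinate excludes one value of $j$. So these sets cover $Z^k$.

An $(s,\eta_k)$-chain in $B_k^j$ has constant $\sigma$ and lies in
$U_\sigma^j$, so its diameter is bounded. A chosen coordinate cannot jump over
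an excluded interval, so it varies by at most $m\eta_k$. The coordinates
outside $\sigma$ are at most $\eta_k$ and have sum at most $m\eta_k$. The one
remaining coordinate therefore varies by at most $km\eta_k$. This proves the
claim.

\smallskip
\emph{Step 2.} We choose the scales $s=s_k$ in Step 1 by downward induction on
$k$. The inductive statement is that each $(r,\ep_m)$-chain in
\[
A_k^j=B_k^j\cup\dots\cup B_{m+1}^j
\]
has diameter at most some $R_k=R_k(m,r,f)$, and has $\Phi$-image of diameter at
most $2(m+1)^2\eta_k=\eta_{k-1}/2$. For $k=m+1$ this is Step 1 with
$s_{m+1}=r$.

For $k\le m$ put $s_k=R_{k+1}+2r$, and note that $\eta_k/2+2\ep_m\le\eta_k$.
Consider an $(r,\ep_m)$-chain in $A_k^j$. If it misses $B_k^j$ we are done by
induction. Otherwise, apply the inductive statement to its maximal subchains
outside $B_k^j$. This shows that its points in $B_k^j$ form an
$(s_k,\eta_k)$-chain, and that every other point is within one
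$(s_k,\eta_k)$-step of these. By Step 1 its diameter is bounded, and its
$\Phi$-image has diameter at most $((m+1)^2+2)\eta_k\le2(m+1)^2\eta_k$.

The sets $A_1^0,\dots,A_1^m$ cover $Z$. By hypothesis (1) every $r$-chain is an
$(r,\ep_m)$-chain, so the lemma follows.
\end{proof}

\subsection{Stabilizers}
For a finite set $\sigma$ of curves, let $G_\sigma$ be the subgroup of
$\Mod(S)$ fixing each of them.

\begin{lemma}\label{stabilizer}
Let $S$ be closed of genus $g\ge2$, and suppose that
$\asdim\Mod(S')\le2\xi(S')$ for all $S'$ of smaller genus and negative Euler
characteristic. If $\sigma$ is a nonempty union of two multicurves in $S$, then
\[
\asdim G_\sigma\le 6g-6-|\sigma| .
\]
\end{lemma}

\begin{proof}
Consider the curves of $\sigma$ which cross some other curve of $\sigma$, and
let $Y_1,\dots,Y_k$ be the components of the subsurface they fill. Let $\omega$
be the multicurve consisting of the boundary curves of the $Y_i$ and the
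remaining curves of $\sigma$. The components of $S\ssm\omega$ are the $Y_i$ and
some further surfaces $S_1,\dots,S_l$, each of genus less than $g$. We have
\[
|\omega|+\sum_i\xi(Y_i)+\sum_j\xi(S_j)=3g-3 .
\]

A finite index subgroup of $G_\sigma$ preserves each curve of $\omega$ and each
of its sides. This subgroup maps to the product of the mapping class groups of
the components, with kernel contained in the twist group $\Z^{|\omega|}$. Its
image in $\Mod(Y_i)$ is finite, because it fixes a filling set of curves. By
(D1),
\[
\asdim G_\sigma\le|\omega|+2\sum_j\xi(S_j).
\]
Each of the two multicurves has at most $\xi(Y_i)$ nonperipheral curves in
$Y_i$. Hence $|\sigma|\le|\omega|+2\sum_i\xi(Y_i)$. Adding the two inequalities
proves the lemma.
\end{proof}

\subsection{The mapping class group}
We are now in a position to prove the linear bound.

\begin{proof}[Proof of Theorem~\ref{th:mod}]
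We induct on the genus. By the Birman exact sequence \cite[Chapter 4]{FM} and
(D1), adding a puncture to a surface of negative Euler characteristic raises
the asymptotic dimension of its mapping class group by at most $2$ if the
surface is closed, and by at most $1$ otherwise. The group $\Mod(S_{0,3})$ is
finite and $\Mod(S_{1,1})$ is virtually free. This settles genus $0$ and $1$.
It also reduces both statements in genus $g\ge2$ to the bound $6g-6$ for the
closed surface $S$.

Let $m=6g-7$ and $\varphi(x)=\log\ell_x(\nu)$. By Lemma~\ref{hyperbolic}(3),
$\varphi$ is $(\log\kappa)$-Lipschitz on $G$. By (D3) it is enough to show, for
each $R$, that the sets $Z=\varphi^{-1}[b,b+R]$ have $\asdim\le m$ uniformly in
$b$.

Fix $r\ge1$. Two points of $Z$ at distance at most $r$ are joined by a geodesic
in
\[
\cS=\varphi^{-1}[\,b-r\log\kappa,\ b+R+r\log\kappa\,].
\]
Apply Theorem~\ref{th:labels} to $\cS$, with $H=e^R\kappa^{2r}$ and
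$\ep=\ep_m/r$. The resulting constant $C$ is independent of $b$. The
restriction of $\Phi$ to $Z$ has supports of size at most $m+1$, and satisfies
hypothesis (1) of Lemma~\ref{weighted}.

To check hypothesis (2), suppose that $Z_\sigma$ is nonempty. If $\sigma$
contains a label which is not a curve, then $Z_\sigma$ is a union of at most
$C$ sets of diameter at most $C$. So it has asymptotic dimension $0$,
uniformly.

Otherwise $\sigma$ is a union of two multicurves, and for $x\in Z_\sigma$ the
curves of $x^{-1}\sigma$ have length at most $C$ in $X_0$. Order the curves of
$\sigma$. The ordered tuple $x^{-1}\sigma$ then lies in a finite set depending
only on $C$. The elements $x$ with a given value $\sigma_0$ of this tuple lie
in a single left coset of $G_{\sigma_0}$, which is isometric to $G_{\sigma_0}$.
By Lemma~\ref{stabilizer} and (D2),
\[
\asdim Z_\sigma\le 6g-6-|\sigma|=m+1-|\sigma|,
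\]
with a control function independent of $\sigma$ and $b$.

Lemma~\ref{weighted} now writes $Z$ as a union of $m+1$ sets whose
$r$-components are bounded independently of $b$. Since $r$ was arbitrary, this
completes the proof.
\end{proof}

\subsection{Teichm\"uller space}
In this subsection $S$ is again allowed to have punctures. We use Minsky's
product regions theorem \cite{Min}: there is $\ep_0>0$ such that, for each
multicurve $\alpha$, the part of $\Teich(S)$ where all curves of $\alpha$ are
shorter than $\ep_0$ is isometric, up to bounded additive error, to the product
of $\Teich(S\ssm\alpha)$ with $|\alpha|$ horoballs in $\HH^2$. Here products
carry the sup metric. We take $\ep_0$ so small that curves shorter than $\ep_0$
are disjoint. We also use Wolpert's inequality \cite{Wol}, which says that
lengths change by a factor of at most $e^{2r}$ over Teichm\"uller distance $r$.

\begin{proof}[Proof of Theorem~\ref{th:teich}]
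Write $\xi=\xi(S)$. We prove the upper bound by induction on $\xi$, the case
$\xi=0$ being trivial. For $0<\ep\le\ep_0$, let $\Omega_k(\ep)$ be the set of
points of $\Teich(S)$ with at most $k$ curves shorter than $\ep$. We show by
induction on $k$ that $\asdim\Omega_k(\ep)\le2\xi$ for all such $\ep$. This
suffices, since $\Omega_\xi(\ep_0)=\Teich(S)$.

The group $\Mod(S)$ acts properly and cocompactly on $\Omega_0(\ep)$. So the
case $k=0$ is Theorem~\ref{th:mod}.

For $k\ge1$, the set $\Omega_k(\ep)$ is the union of $\Omega_{k-1}(\ep)$ and
the sets $Z_\alpha$ on which the curves shorter than $\ep$ are exactly those of
a $k$-component multicurve $\alpha$. The product regions theorem and the
induction on $\xi$ give
\[
\asdim Z_\alpha\le2(\xi-k)+2k=2\xi .
\]
This bound is uniform, since there are finitely many orbits of multicurves.
Given $r$, let
\[
Y_r=\Omega_k(\ep)\cap\Omega_{k-1}(e^{-2r}\ep).
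\]
This set contains $\Omega_{k-1}(\ep)$, and $\asdim Y_r\le2\xi$ by the induction
on $k$. At a point of $Z_\alpha\ssm Y_r$, all curves of $\alpha$ are shorter
than $e^{-2r}\ep$. By Wolpert's inequality, such a point is at distance more
than $r$ from every other $Z_\beta$. Now (D2) gives
$\asdim\Omega_k(\ep)\le2\xi$.

For the lower bound, take $\alpha$ to be a pants decomposition. Its product
region is coarsely equivalent to a product of $\xi$ horoballs, which contains
arbitrarily large balls of the Hadamard manifold $(\HH^2)^\xi$. The exponential
map does not decrease distances. So this product contains topological
$2\xi$-cubes whose opposite faces are arbitrarily far apart. By Lebesgue's
covering theorem, each of its open covers by sets of bounded diameter has
multiplicity at least $2\xi+1$. Hence $\asdim\Teich(S)\ge2\xi$.
\end{proof}

\end{document}
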